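\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}\newcommand{\T}{{\mathbb T}}
\newcommand{\PP}{{\bf P}}\newcommand{\E}{{\bf E}}
\newcommand{\cE}{{\cal E}}\newcommand{\cR}{{\cal R}}
\newcommand{\cZ}{{\cal Z}}\newcommand{\cN}{{\cal N}}
\newcommand{\cF}{{\cal F}}\newcommand{\cU}{{\cal U}}
\newcommand{\p}{\partial}\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\lan}{\langle}\newcommand{\ran}{\rangle}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Whitham averaging for the randomly perturbed focusing NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
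\maketitle

\begin{abstract}
We study the weakly damped and randomly forced equation
$$
\dot u-iu_{xx}-2i|u|^2u=\nu(f-\alpha u)+\sqrt\nu\,\eta(t,x),\qquad x\in\R/\Z,
$$
where $\eta$ is a smooth non-degenerate noise, white in time. For $\nu=0$ the equation is integrable, but it has homoclinic orbits and no global Birkhoff coordinates. We prove that for almost every initial datum, of any size, the isospectral torus containing $u(t)$ converges on time intervals of order $\nu^{-1}$ to a diffusion process, the unique solution of the averaged (Whitham) equation. The main step is an estimate, uniform in $\nu$, which keeps the solution away from the potentials with a multiple periodic eigenvalue.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The focusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
\dot u=X(u):=iu_{xx}+2i|u|^2u,\qquad x\in\T=\R/\Z,
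\end{equation}
was integrated by Zakharov and Shabat. Its flow $S_t$ preserves the Floquet discriminant $\Delta(\lambda,u)$ of their spectral problem, and hence the periodic eigenvalues, which are the zeros of $\Delta^2-4$. Let $[u]$ be the connected component of $u$ in the set $\{v\in L^2:\Delta(\cdot,v)=\Delta(\cdot,u)\}$. Kappeler and Topalov \cite{KT20} proved that if all periodic eigenvalues of $u$ are simple, then $[u]$ is a torus, and near it there are Birkhoff coordinates in which \eqref{nls} becomes
\begin{equation}\label{bnf}
\dot z_j=-i\omega_j(I)z_j,\qquad I_j=|z_j|^2,\quad j\in\Z .
\end{equation}
We denote by $\cR$ the open set covered by such coordinate systems, and by $Q=\{[u]:u\in\cR\}$ the space of its tori.

For the KdV and the defocusing NLS equations a single coordinate system covers the whole phase space. This is not so for \eqref{nls}. The modulational instability is tied to non-real multiple eigenvalues. The corresponding isospectral sets contain homoclinic orbits \cite{LM}, and Birkhoff coordinates break down there \cite{KT18}. Passages through these sets, known as homoclinic crossings, are a much studied source of chaos in perturbations of \eqref{nls}; see \cite{MS,LMSW}.

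They are also an obstacle to averaging. Stochastic averaging goes back to Khasminskii \cite{Kh}. For finite-dimensional integrable systems it was justified inside a domain of action-angle or Birkhoff coordinates in \cite{FW03,HKP}; for passages through separatrices see \cite{FW04,BR}. Kuksin and Piatnitski \cite{KP} proved an averaging theorem for the damped-driven KdV equation, and Kuksin \cite{Ku10} identified the limit by means of an effective equation. Deterministic perturbations of KdV with typical initial data were treated in \cite{Hu}, and perturbations of linear Schr\"odinger equations in \cite{Ku13}. All these results on PDEs use coordinates defined on the whole phase space. We know of no averaging theorem for an integrable PDE which covers solutions that are free to approach its unstable isospectral sets. The purpose of this paper is to prove one.

We consider the equation
\begin{equation}\label{eq}
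\dot u=X(u)+\nu(f-\alpha u)+\sqrt\nu\,\eta,\qquad
\eta=\frac{\p}{\p t}\sum_{k\in\Z}b_k\beta_k(t)e^{2\pi ikx}.
\end{equation}
Here $f\in C^\infty(\T)$, $\Re\alpha\ge0$, and the real and imaginary parts of the $\beta_k$ are independent standard Wiener processes. For constant $f$ this is the Lugiato--Lefever equation with noise. We assume that
\begin{equation}\label{b}
0<b_k\le C_N(1+|k|)^{-N}\qquad\text{for all } k,\ N.
\end{equation}
Let $u^\nu(\tau)$ be the solution, written in the slow time $\tau=\nu t$. If $\vp$ is a first integral of \eqref{nls}, then Ito's formula reads $d\vp=L\vp\,d\tau+d(\text{martingale})$, where the operator $L$ is independent of $\nu$. So one expects that as $\nu\to0$ the torus $[u^\nu(\tau)]$ moves as a diffusion in $Q$ with the generator
\begin{equation}\label{W}
\vp\mapsto\lan L\vp\ran,
\end{equation}
where $\lan\cdot\ran$ is the mean value over a torus. In each coordinate system this is the usual averaged stochastic equation for the actions $I_j$. We call it the {\it Whitham equation}; the precise definition is in Section~\ref{s5}. Its solution is defined up to a time $\zeta\le\infty$, when it leaves $Q$.
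\smallskip

\noindent{\bf Theorem A.} {\it Let $u_0\in\cR\cap H^2$. The Whitham equation has a maximal solution $q(\tau)$, $0\le\tau<\zeta$, with $q(0)=[u_0]$, and it is unique in law. If $\nu\to0$ and $u^\nu(0)\to u_0$ in $H^2$, then for any $T>0$ and any open set $G\subset C([0,T];Q)$}
\begin{equation}\label{A}
\liminf\PP\{[u^\nu]\in G\}\ge\PP\{\zeta>T,\ q\in G\}.
\end{equation}

The event on the left includes the requirement that $u^\nu$ stays in $\cR$. Inequality \eqref{A} expresses convergence in distribution up to the time $\zeta$, so the main question is whether $\zeta$ can be finite. Fix any integer $n\ge2$, any $u_*\in C^\infty$ and any $\e_0>0$. Let $\gamma$ be the law of the random function
\begin{equation}\label{gamma}
u_*+\e_0\sum_k\beta_k(1)\,(1+4\pi^2k^2)^{-(n+1)/2}e^{2\pi ikx}.
\end{equation}
This is a Gaussian measure on $H^n$ with full support. For example, it may describe a small random perturbation of an unstable plane wave. Random initial data are always taken independent of the noise.
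\smallskip

\noindent{\bf Theorem B.} {\it Let $u^\nu(0)$ have the law $\gamma$. For any $T,\e>0$ there is a compact set ${\cal C}\subset L^2$, consisting of potentials all of whose periodic eigenvalues are simple, such that for every $\nu>0$}
$$
\PP\{u^\nu(\tau)\in{\cal C}\ \text{ for all }\ 0\le\tau\le T\}\ge1-\e .
$$

\noindent{\bf Theorem C.} {\it For $\gamma$-almost every $u_0$, and also for every $u_0$ in a residual subset of $C^\infty$, we have $u_0\in\cR$ and $\zeta=\infty$ almost surely. If $u^\nu(0)=u_0$ is such a point, then for every $T$
$$
[u^\nu(\cdot)]\to q(\cdot)\quad\text{in distribution in }C([0,T];Q)\text{ as }\nu\to0,
$$
and for every bounded continuous function $F$ on $L^2$}
\begin{equation}\label{equi}
\int_0^T\big(F(u^\nu(\tau))-\lan F\ran([u^\nu(\tau)])\big)\,d\tau\to0\quad\text{\it in probability.}
\end{equation}

In particular, the processes $\Delta(\cdot,u^\nu(\tau))$ converge in distribution. There is no smallness assumption, no passage to subsequences, and no gluing condition on the unstable isospectral sets.

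The proof of Theorem~A takes two tools from earlier work. From \cite{KP} we take the use of Ito's formula for first integrals, together with the analyticity of the frequencies, to show that little time is spent near resonances. From \cite{Ku10} we take the effective equation, which we use locally to get uniqueness.

The new difficulty is Theorem~B. Kappeler, Lohrmann and Topalov \cite{KLT} showed that potentials with multiple eigenvalues lie, roughly speaking, on submanifolds of codimension two. A fixed non-degenerate diffusion would miss such a set. But our equation has a drift of size $\nu^{-1}$, so only first integrals may serve as test functions. We prove that the set has zero capacity even when the capacity is computed with functions of $\Delta$ alone (Lemma~\ref{cap}). We then estimate hitting probabilities by an energy inequality for the backward Kolmogorov equation. The fast drift disappears from this inequality since we use the invariant weighted Gaussian measures of Zhidkov \cite{Zh}. Their mean and covariance are made to depend on time, and this allows us to treat any noise satisfying \eqref{b}.
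\medskip

{\bf What is left open.} We do not know whether $\zeta=\infty$ for {\it every} $u_0\in\cR\cap H^2$. We do not study the limit $\tau\to\infty$, or viscous damping. Our argument does not apply to a noise which keeps solutions even in $x$.
\medskip

\noindent{\it Notation.} $H^n$ is the Sobolev space of complex functions on $\T$, regarded as a real Hilbert space with norm $\|\cdot\|_n$, and $H=H^0=L^2$. Closed balls of $H^n$ are compact in $H^l$ for $l<n$. The projection to the Fourier modes $|k|\le N$ is $\Pi_N$. A {\it first integral} is a function which is constant along the flow $S_t$. Constants $C$ never depend on $\nu$.

\section{Solutions of the perturbed equation}\label{s1}

Let $\{e_j\}$ be the basis of $H$ formed by the functions $e^{2\pi ikx}$ and $ie^{2\pi ikx}$, and let $b_j$ be the corresponding numbers $b_k$. In the slow time \eqref{eq} reads
\begin{equation}\label{slow}
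du=\nu^{-1}X(u)\,d\tau+P(u)\,d\tau+d\xi,\qquad P(u)=f-\alpha u,
\end{equation}
where $\xi=\sum b_j\beta_j(\tau)e_j$ with independent real Wiener processes $\beta_j$. We allow the value $\nu=\infty$, for which \eqref{slow} is called the {\it linear equation}. Put
$$
L\vp=d\vp[P]+\frac12\sum_jb_j^2\,d^2\vp[e_j,e_j],\qquad D\vp=\big(b_j\,d\vp[e_j]\big)_j\in\ell^2 .
$$
By \eqref{b}, $D\vp(u)=0$ only if $d\vp(u)=0$.

Equation \eqref{nls} has the classical first integrals $E_0=\|u\|_0^2$ and
$$
E_n=\|\p_x^nu\|_0^2+R_n(u),\qquad n\ge1 .
$$
Here $R_n$ is a finite sum of integrals of monomials in $u,\bar u$ and their derivatives. A monomial of degree $d$ has $d\ge4$ and contains $2n+2-d$ derivatives, at most $n-1$ on each factor. In particular, $R_{n+1}$ is a continuous polynomial on $H^n$ if $n\ge1$. We set $\cE_n=E_n+C_n(1+E_0)^{K_n}$ with large constants $C_n,K_n$. The next two lemmas are standard and are proved in the Appendix.

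\begin{lemma}\label{apr}
Let $n\ge2$, $u_0\in H^n$ and $0<\nu\le\infty$. Equation \eqref{slow} has a unique solution $u\in C([0,\infty);H^n)$ with $u(0)=u_0$. Moreover:

i) $1+\|u\|_n^2\le C\cE_n(u)$, and $\PP\{\sup_{\tau\le T}\cE_n(u(\tau))\ge\rho\}\le e^{CT}\cE_n(u_0)/\rho$;

ii) if $\vp\in C^2(H^l)$, $0\le l\le n$, is a first integral, then $\vp(u(\tau))-\int_0^\tau L\vp\,ds$ is a local martingale with bracket $\int_0^\tau|D\vp|^2ds$;

iii) for each $t\ge0$, $\|u(\nu t)-S_tu_0\|_n\to0$ in probability as $\nu\to0$, uniformly for $u_0$ in bounded sets.
\end{lemma}

For $h>0$ let $u_h$ be the process which starts at $u_0$, solves the linear equation on the intervals $[jh,(j+1)h)$, and jumps according to the rule $u_h(jh)=S_{h/\nu}u_h(jh-0)$, $j\ge1$.

\begin{lemma}\label{split}
For fixed $\nu$ and $T$, $\ \sup_{\tau\le T}\|u_h(\tau)-u(\tau)\|_n\to0$ in probability as $h\to0$.
\end{lemma}

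\section{Preliminaries on the focusing NLS equation}\label{s2}

For $u\in H$ and $\lambda\in\C$ let $Y(x)$ solve
\begin{equation}\label{zs}
Y_x=UY,\quad Y(0)={\rm Id},\qquad
U=\begin{pmatrix}-i\lambda&u\\-\bar u&i\lambda\end{pmatrix}.
\end{equation}
Put $M=Y(1)$ and $\Delta=\tr M$. The matrix $M$ is entire in $\lambda$ and real analytic in $u$, with derivatives bounded on bounded sets \cite{GKP}. Let $\cZ\subset H$ be the set of potentials for which $\Delta^2-4$ has a multiple zero.

By a {\it chart} we mean a real analytic diffeomorphism $\Psi$ of an open set $W\subset H$ onto an open subset of $\ell^2(\Z;\C)$ with two properties.
\begin{itemize}
\item[(a)] If $u\in W$, then $[u]\subset W$ and $\Psi([u])=\{z:|z_j|=|\Psi_j(u)|\ \forall j\}$.
\item[(b)] $\Psi$ restricts to a real analytic diffeomorphism of $W\cap H^1$ onto an open subset of $\{z:\sum(1+j^2)|z_j|^2<\infty\}$. There \eqref{nls} takes the form \eqref{bnf}, where the $\omega_j$ are real analytic and depend only on the actions.
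\end{itemize}

\begin{theorem}\label{KT}
i) {\rm(\cite{KT20}, Theorem 1.1 and Corollary 1.1.)} Every $u\in H\setminus\cZ$ lies in the domain of a chart.

ii) {\rm(\cite{KLTZ}.)} The point $u=0$ lies in the domain of a chart, in which
\begin{equation}\label{freq}
\omega_j=(2\pi j)^2-4\sum_lI_l+2I_j+\text{terms of higher order in }I.
\end{equation}
\end{theorem}

The chart in ii) is a restriction of the complex analytic Birkhoff map of the defocusing equation. So \eqref{freq} is the known expansion of the defocusing frequencies (see \cite{GK03,Kor}), with the sign of the actions reversed.

The set $\cR$ is the union of the domains of all charts. We give $Q$ the Hausdorff metric induced from $H$. In a chart, convergence of tori is equivalent to convergence of their actions in $\ell^1$. So $Q$ is a Polish space, and the map $u\mapsto[u]$ is continuous on $\cR$. We identify subsets of $Q$ with the corresponding subsets of $\cR$.

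Consider a torus with actions $I^0$ in some chart, and the polynomial
$$
\varrho(z)=\sum_j(I_j-I_j^0)^2+\Big(\sum_jI_j-\sum_jI^0_j\Big)^2 .
$$
If $\varrho\to0$, then the actions and their sum converge, so $I\to I^0$ in $\ell^1$. Hence the sets $\{\varrho<r\}$ form a base of neighbourhoods of the torus. The torus is compact. Therefore for small $r$ the set $\Psi^{-1}\{\varrho\le r\}$ is bounded and closed in $H$, and all derivatives of $\Psi$ and $\Psi^{-1}$ are bounded on this set and on its image. For such $r$ we call $\Psi^{-1}\{\varrho<r\}$ a {\it patch}. A {\it test function} is a function $\vp\in C^2_b(H)$ which is supported in a patch and is constant on each torus. Test functions are first integrals. Those of the form $\chi(\varrho)$ already separate the points of $Q$.

Choose smooth test functions $\psi_1,\psi_2,\ldots\ge0$ whose positivity sets cover $\cR$, and put
$$
O_l=\{\psi_1+\dots+\psi_l>1/l\}.
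$$
Then $\overline O_l\subset O_{l+1}$, where the closure is taken in $H$, and each compact subset of $\cR$ lies in some $O_l$.

\section{Solutions avoid the singular set}\label{s3}

In this section we prove Theorem~B. Fix $n$, $\gamma$ and $T$, and let $\tau\in[0,T+1]$. Denote by $\gamma_\tau$ the law at time $\tau$ of the solution of the linear equation with initial law $\gamma$. It is Gaussian, with a smooth mean $u_*(\tau)$ and independent coordinates. The variance of the real and of the imaginary part of the $k$-th Fourier coefficient $\hat u_k$ is
$$
\sigma_k(\tau)=e^{-2\tau\Re\alpha}\e_0^2(1+4\pi^2k^2)^{-n-1}+b_k^2\int_0^\tau e^{-2s\Re\alpha}ds .
$$
Put $a(\tau)=\e_0^{-2}e^{2\tau\Re\alpha}$. By \eqref{b}, the sequence $b_k^2/\sigma_k$ is bounded, and
$$
a(\tau)(2\pi k)^{2n+2}-1/\sigma_k(\tau)=O\big((1+|k|)^{2n}\big).
$$
The same estimate holds for the $\tau$-derivative of the left-hand side. Therefore the expression
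\begin{equation}\label{V}
V_\tau(u)=\frac{a(\tau)}2E_{n+1}(u)-\sum_k\frac{|\hat u_k|^2-2\Re\big(\hat u_k\,\overline{\hat u_{*k}(\tau)}\big)}{2\sigma_k(\tau)}
\end{equation}
extends to a continuous polynomial on $H^n$, which is $C^1$-smooth in $\tau$. Formally, $e^{-V_\tau}\gamma_\tau$ has the density $e^{-aE_{n+1}/2}$. The following lemma is a version of the result of \cite{Zh}; we prove it in the Appendix.

\begin{lemma}\label{inv}
For each $\tau$ the $\sigma$-finite measure $e^{-V_\tau}\gamma_\tau$ is invariant under the flow $S_t$ on $H^n$.
\end{lemma}

Put $\Omega_\rho=\{u\in H^n:\cE_n(u)\le\rho\}$. For a Lipschitz function $g$ on $H^n$ let
$$
|\nabla g|(u)=\limsup_{v,v'\to u}\frac{|g(v)-g(v')|}{\|v-v'\|_n},\qquad
\cN(g)^2=\sup_\tau\int\big(g^2+|\nabla g|^2\big)\,d\gamma_\tau .
$$
The function $|\nabla g|$ is upper semicontinuous. Let $\cU$ be open in $H$. A {\it $\rho$-barrier} for $\cU$ is a Lipschitz first integral $g:H^n\to[0,1]$ which equals $1$ on $\cU\cap\Omega_\rho$ and vanishes outside $\Omega_{\rho+1}$.

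\begin{lemma}\label{cap}
The set $\cZ$ is covered by countably many sets $\cZ_i$ with the following property. For any $\rho,\e>0$ there are an open set $\cU\supset\cZ_i$ in $H$ and a $\rho$-barrier $g$ for $\cU$ such that $\cN(g)<\e$.
\end{lemma}

The proof is spectral-theoretic and is given in Section~\ref{s7}. The next lemma turns this information into a hitting estimate.

\begin{lemma}\label{hit}
Let $u(0)$ have the law $\gamma$, and let $g$ be a $\rho$-barrier for $\cU$. Then for $0<\nu\le\infty$
$$
\PP\Big\{\sup_{\tau\le T+1}\cE_n(u(\tau))<\rho,\ \ u(\tau)\in\cU\text{ for some }\tau\le T\Big\}\le C\cN(g),
$$
where $C$ is independent of $\nu$, $\cU$ and $g$.
\end{lemma}

\begin{proof}
Put $\varkappa_\tau=\exp(-\chi_0(\cE_n)V_\tau)$, where $\chi_0$ is smooth, compactly supported and equal to $1$ on $[0,\rho+1]$. The functions $\varkappa$, $1/\varkappa$, $|D\varkappa|$ and $(\p_\tau+L)\varkappa$ are bounded. Let $|\cdot|_\tau$ be the norm in $L^2(\varkappa_\tau\gamma_\tau)$, and let $T_h$ be the transition operators of the linear equation.

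{\bf Step 1:} an energy inequality. We claim that for every bounded Lipschitz function $w$ on $H^n$
\begin{equation}\label{one}
|(T_hw-g)_+|_\tau^2\le e^{Ch}\Big(|(w-g)_+|^2_{\tau+h}+Ch\,\cN(g)^2\Big).
\end{equation}
Replace $w$, $g$ and $\varkappa$ by their compositions with $\Pi_N$. The linear equation is diagonal in the Fourier basis, so the problem becomes finite-dimensional. After mollifying we may also assume that $g$ is smooth. The constants below do not depend on these approximations. They are removed at the end by dominated convergence and the upper semicontinuity of $|\nabla g|$.

Let $p_s$ be the density of $\Pi_N\gamma_s$, and put $Z=(T_{\tau+h-s}w-g)_+$ for $\tau\le s\le\tau+h$. Since $(\p_s+L)T_{\tau+h-s}w=0$, we have $(\p_s+L)Z^2=|DZ|^2-2ZLg$. Hence
$$
\frac d{ds}\int\varkappa Z^2p=\int\Big(\varkappa|DZ|^2-2\varkappa ZLg+2Z\,DZ\cdot D\varkappa+Z^2(\p_s+L)\varkappa\Big)p .
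$$
An integration by parts gives
$$
-2\int\varkappa Z(Lg)\,p=\int\Big(D(\varkappa Z)\cdot Dg+\varkappa Z\,dg[y]\Big)p,
$$
where $y=\sum_jb_j^2(\p_{e_j}\log p)\,e_j-2\Pi_NP(u)$. The first term of $y$ is obtained from $u_*(s)-u$ by the bounded Fourier multiplier $b_k^2/\sigma_k$. So $\|y\|_n\le C$ on the support of $g$. Also, $|Dg|\le C|\nabla g|$. Absorbing all terms with $DZ$ into $\varkappa|DZ|^2$, we get
$$
\frac d{ds}\int\varkappa Z^2p\ge-C\int\varkappa Z^2p-C\int|\nabla g|^2p,
$$
and \eqref{one} follows.

{\bf Step 2:} iteration. Let $h\le1$, $J=\lceil T/h\rceil$ and $S=S_{h/\nu}$. Let $\chi$ be a Lipschitz function of $\cE_n$ with values in $[0,1]$, equal to $1$ on $\Omega_\rho$ and to $0$ outside $\Omega_{\rho+1}$. Define the Lipschitz functions
$$
w_J=\chi g,\qquad w_j=\chi\max\big(g,\,T_h(w_{j+1}\circ S)\big),\quad 0\le j<J.
$$
By backward induction and the Markov property, $\int w_0\,d\gamma$ bounds from above the probability that all the points $u_h(jh)$, $j\le J$, lie in $\Omega_\rho$ and one of them lies in $\cU$.

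We have $(w_j-g)_+\le(T_h(w_{j+1}\circ S)-g)_+$. Since $g$ is a first integral,
$$
(w_{j+1}\circ S-g)_+=(w_{j+1}-g)_+\circ S .
$$
This function vanishes outside the invariant set $\Omega_{\rho+1}$, on which $\varkappa_\tau=e^{-V_\tau}$. By Lemma~\ref{inv}, composition with $S$ does not change its norm. So \eqref{one} shows that the numbers $y_j=|(w_j-g)_+|^2_{jh}$ satisfy
$$
y_J=0,\qquad y_j\le e^{Ch}\big(y_{j+1}+Ch\,\cN(g)^2\big).
$$
Thus $y_0\le C\cN(g)^2$, and $\int w_0\,d\gamma\le C\cN(g)$. Now let $h\to0$ and use Lemma~\ref{split}.
\end{proof}

\noindent{\it Proof of Theorem B.} By Lemma~\ref{apr} we can find $\rho$ such that $\sup_{\tau\le T+1}\cE_n<\rho$ with probability at least $1-\e/2$, for all $\nu$. By Lemma~\ref{cap} we can choose open sets $\cU_i\supset\cZ_i$, $i\ge1$, for which the bound of Lemma~\ref{hit} is less than $\e2^{-i-1}$. Let $B$ be a closed ball of $H^n$ containing $\Omega_\rho$. Then ${\cal C}=B\setminus\bigcup_i\cU_i$ is the required set. The proof also covers $\nu=\infty$.\qed

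\section{Averaging along the NLS flow}\label{s4}

Below $k$ denotes a non-zero integer sequence with finite support. A point $u\in W\cap H^1$ is called {\it non-resonant} in a chart if all $z_j\ne0$ and all $k\cdot\omega\ne0$.

\begin{lemma}\label{twist}
In any chart, no function $k\cdot\omega$ vanishes on a non-empty open subset of $W\cap H^1$.
\end{lemma}

\begin{proof}
Call $u$ {\it transitive} if its orbit is dense in $[u]$. This notion does not refer to a chart. By Kronecker's theorem, a point with all $z_j\ne0$ is transitive if and only if it is non-resonant. Consider a connected component of $W\cap H^1$, in the topology of $H^1$. If no $k\cdot\omega$ vanishes on it identically, then by analyticity its transitive points form a residual set. Otherwise they form a meagre set. By Baire's theorem, components of different types cannot intersect, even if they belong to different charts. So $\cR\cap H^1$ is a disjoint union of two open sets, $\cR_1$ and $\cR_2$, formed by the components of the first and of the second type. We have to show that $\cR_2$ is empty.

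The set $\cR_1$ contains the origin. Indeed, if $k\cdot\omega\equiv0$ near $0$, then \eqref{freq} gives $k_l=2\sum_jk_j$ for all $l$. Taking $l$ outside the support of $k$, we see that $k=0$.

Apply Theorem~B with $n=2$, $\nu=\infty$, $\alpha=0$ and $f=0$. It shows that almost surely the path $u(0)+\xi(\tau)$, $0\le\tau\le1$, stays in $\cR$. This path is continuous in $H^1$, so it cannot join $\cR_1$ with $\cR_2$. But the joint law of its end-points has full support in $H^2\times H^2$. Hence $\cR_2=\emptyset$.
\end{proof}

Let $\Phi_\theta z=(e^{i\theta_j}z_j)_j$ for $\theta\in(\R/2\pi\Z)^\Z$, and let $d\theta$ be the Haar probability measure. For a continuous function $F$ on $H$ define
$$
\lan F\ran([u])=\int F\big(\Psi^{-1}\Phi_\theta\Psi(u)\big)\,d\theta .
$$
This is a continuous function of the torus. If $u$ is non-resonant, then by Weyl's theorem
\begin{equation}\label{weyl}
F_t(u):=\frac1t\int_0^tF(S_su)\,ds\to\lan F\ran([u])\quad\text{as }t\to\infty .
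\end{equation}
By Lemma~\ref{twist}, the points which are non-resonant in two given charts are dense in the intersection of their domains. So $\lan F\ran$ does not depend on the chart.

Now fix $l,\rho$ and $T$, and let $u^\nu(0)\in O_l$ be bounded in $H^2$. Let $\vartheta$ be the minimum of $T$ and the first time when $u^\nu\notin O_l$ or $\cE_2(u^\nu)\ge\rho$. Before this time the solution stays in a set $K\subset\cR$ which is compact in $H^1$. Define measures on $K$ by
$$
\mu^\nu(A)=\E\int_0^\vartheta{\bf 1}_A(u^\nu(\tau))\,d\tau .
$$

\begin{lemma}\label{occ}
Let $\mu$ be a weak limit of the measures $\mu^\nu$ along a sequence $\nu\to0$. Then $\mu$-almost every point of any patch is non-resonant in the corresponding chart.
\end{lemma}

\begin{proof}
Let $g:W\cap H^1\to\R^d$ be a smooth map such that $|g|$ is a first integral, and let $\psi\ge0$ be a test function supported in the patch. We first show that
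\begin{equation}\label{zero}
\mu\{\psi>0,\ g=0,\ dg\ne0\}=0 .
\end{equation}
Take $\chi\in C_0^\infty(\R)$ with $\chi'(0)=1$. The function $\vp_\delta=\psi\,\delta^2\chi(|g|^2/\delta^2)$ is a first integral of class $C^2(H^1)$. By Lemma~\ref{apr}, $|\int L\vp_\delta\,d\mu^\nu|\le C\delta^2$. Since $L\vp_\delta$ is continuous on $K$, the same bound holds for $\mu$. On $K$ we have
$$
L\vp_\delta=\psi\Big(\chi'(|g|^2/\delta^2)\,|Dg|^2+2\chi''(|g|^2/\delta^2)\,\frac{|g\cdot Dg|^2}{\delta^2}\Big)+O(\delta).
$$
As $\delta\to0$, this converges boundedly to $\psi|Dg|^2{\bf 1}_{\{g=0\}}$. This proves \eqref{zero}.

Taking $g=z_j$ we see that almost everywhere in the patch all $z_j\ne0$. Next, let $\omega^k=k\cdot\omega$, and let $\p_j$ be the derivative at $s=0$ along the scaling $z_j\mapsto e^sz_j$. Every iterated derivative $\p^\beta\omega^k$ is analytic and depends only on the actions, so it is a first integral.

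Let $z$ be a point with all $z_j\ne0$ and $\omega^k(z)=0$. Suppose that all $\p^\beta\omega^k$ vanish at $z$. Then by analyticity $\omega^k$ vanishes at all points of a small ball around $z$ which differ from $z$ in finitely many coordinates. These points are dense in the ball, which contradicts Lemma~\ref{twist}. So for some $\beta$ and $j$ the function $g=\p^\beta\omega^k$ satisfies $g(z)=0$ and $\p_jg(z)\ne0$. There are countably many such functions $g$, and \eqref{zero} completes the proof.
\end{proof}

\begin{lemma}\label{aver}
For any continuous function $F$ on $H$,
$$
\E\sup_{\tau\le\vartheta}\Big|\int_0^\tau\big(F(u^\nu)-\lan F\ran([u^\nu])\big)\,ds\Big|\to0\quad\text{as }\nu\to0 .
$$
\end{lemma}

\begin{proof}
Fix $t$, and let $t'\le t$. By Lemma~\ref{apr}\,iii) and the Markov property, on the event $\{s+\nu t'\le\vartheta\}$ the difference $F(S_{t'}u^\nu(s))-F(u^\nu(s+\nu t'))$ is bounded and tends to zero in probability. A shift of time by $\nu t'$ changes the integral of $F(u^\nu)$ by $O(\nu)$. So we may replace $F(u^\nu)$ by $F_t(u^\nu)$, with an error which vanishes as $\nu\to0$. After this the expectation is at most $\int|F_t-\lan F\ran|\,d\mu^\nu$. The integrand is continuous on $K$. So along any sequence for which $\mu^\nu$ converges to a measure $\mu$, the upper limit is at most $\int|F_t-\lan F\ran|\,d\mu$. By \eqref{weyl} and Lemma~\ref{occ}, this tends to zero as $t\to\infty$.
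\end{proof}

\section{The Whitham equation}\label{s5}

Let $O\subset Q$ be open. A continuous $Q$-valued process $q$, stopped at its exit time $\theta_O$ from $O$, {\it solves the Whitham equation in $O$} if for every test function $\vp$ the process
$$
\vp(q(\tau))-\int_0^{\tau\wedge\theta_O}\lan L\vp\ran(q(s))\,ds
$$
is a martingale. In a chart the actions of a solution have the drifts $\lan LI_j\ran$ and the diffusion matrix $\lan DI_j\cdot DI_l\ran$.

\begin{lemma}\label{uniq}
The law of a solution in $O_l$ is determined by its initial law.
\end{lemma}

\begin{proof}
Uniqueness for a martingale problem is a local property \cite[Section~4.6]{EK}. So it suffices to prove it in a set $O=\Psi^{-1}\{\varrho<r'\}$, where $\Psi^{-1}\{\varrho<r\}$ is a patch and $r'<r$. Let $\chi$ be a smooth function of $\varrho$, supported in $\{\varrho<r\}$ and equal to $1$ near $\{\varrho\le r'\}$. Put
$$
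p=\chi^2\cdot(L\Psi)\circ\Psi^{-1},\qquad s_j=\chi\cdot\big(b_j\,d\Psi[e_j]\big)\circ\Psi^{-1},
$$
and extend these maps by zero to $\ell^2$. Following \cite{Ku10}, consider the effective equation
\begin{equation}\label{eff}
dz=\int\Phi_{-\theta}\,p(\Phi_\theta z)\,d\theta\,d\tau+\sum_j\int\Phi_{-\theta}\,s_j(\Phi_\theta z)\,W_j(d\tau,d\theta),
\end{equation}
where the $W_j$ are independent white noises with intensity $d\tau\,d\theta$. The maps $\Phi_\theta$ are linear isometries. So the drift and the Hilbert--Schmidt diffusion coefficient of \eqref{eff} have bounded derivatives of all orders. Hence \eqref{eff} is well posed in $\ell^2$. For a smooth function $w$ with bounded derivatives, $w_\tau(z)=\E_zw(z(\tau))$ belongs to $C_b^2$ and solves the Kolmogorov equation $\p_\tau w_\tau=\bar Lw_\tau$, where $\bar L$ is the generator of \eqref{eff}; see \cite[Chapter~9]{DZ}.

Equation \eqref{eff} is invariant in law under the rotations $\Phi_\theta$. So if $w$ is rotation invariant, then so is $w_\tau$. On rotation invariant functions,
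$$
\bar Lw=\chi^2\lan L(w\circ\Psi)\ran .
$$
Consider the martingale problem for this operator on the space of actions, with all rotation invariant $w\in C_b^2$ as test functions. The actions of solutions of \eqref{eff} solve it. For any solution $I(\cdot)$ the quantity $\E\,w_{\tau-s}(I(s))$ does not depend on $s$. This determines the law of $I(\tau)$, so the problem is well posed \cite[Theorem~4.4.2]{EK}. Therefore the problem stopped at the exit from $O$ has a unique solution as well \cite[Theorem~4.6.1]{EK}. Since $\chi=1$ near $\overline O$, every solution of the Whitham equation in $O$ solves this stopped problem.
\end{proof}

Existence of solutions in $O_l$ is proved in the next section. By Lemma~\ref{uniq} their laws are consistent as $l$ grows. So they define the {\it maximal solution} $q(\tau)$, $0\le\tau<\zeta$, where $\zeta=\lim_l\theta_{O_l}$.

\section{Passage to the limit}\label{s6}

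\noindent{\it Proof of Theorem A.} Fix $T$, and let $u_0\in O_l$. Denote by $q^\nu$ the process $[u^\nu]$, stopped at its exit from $O_{l+1}$. By Lemma~\ref{apr}\,i), up to an event of arbitrarily small probability it takes values in a compact subset of $Q$, independent of $\nu$. For each test function $\vp$ the process $\vp(q^\nu)$ has bounded drift and bounded diffusion, so these processes are tight. A countable family of test functions separates the points of $Q$, and so embeds each compact set homeomorphically into $\R^\infty$. Hence the laws of $q^\nu$ are tight in $C([0,T];Q)$. Let $\tilde q$ be a limit in distribution along a subsequence.

Let $\vp$ be a test function supported in $O_{l+1}$. Then $\vp$ and $\lan L\vp\ran$ vanish on the boundary of $O_{l+1}$. Apply Lemma~\ref{apr}\,ii), and then Lemma~\ref{aver} with $F=L\vp$, letting $\rho\to\infty$ afterwards. We find that
$$
\vp(q^\nu(\tau))-\int_0^\tau\lan L\vp\ran(q^\nu(s))\,ds
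$$
differs from a martingale by a term which tends to zero in $L^1$. This expression is a bounded continuous functional of the path. So for $\tilde q$ it is a martingale.

Any test function coincides near $\overline O_l$ with one supported in $O_{l+1}$: multiply it by a suitable function of $\psi_1+\dots+\psi_{l+1}$. Therefore $\tilde q$, stopped at its exit from $O_l$, solves the Whitham equation in $O_l$. This proves existence. By Lemma~\ref{uniq}, the laws of $\tilde q$ and of the maximal solution $q$ agree on the set of paths which stay in $O_l$.

Let $G$ be open, and let $G_l$ be the open set of those paths in $G$ which stay in $O_l$. The portmanteau theorem gives
$$
\liminf\PP\{[u^\nu]\in G\}\ge\liminf\PP\{q^\nu\in G_l\}\ge\PP\{\zeta>T,\ q\in G_l\}.
$$
Since the sets $G_l$ increase to $G$, we get \eqref{A}.\qed
\smallskip

In the same way, if $G'$ is a closed set of paths with values in some $\overline O_l$, then
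\begin{equation}\label{closed}
\limsup\PP\{[u^\nu]\in G'\}\le\PP\{\zeta>T,\ q\in G'\}.
\end{equation}

\noindent{\it Proof of Theorem C.} For $u_0\in\cR\cap H^2$ put $\pi_T(u_0)=\PP_{u_0}\{\zeta>T\}$. Let ${\cal C}$ be the set from Theorem~B, and let
$$
p_\e(u_0)=\limsup_{i\to\infty}\PP_{u_0}\{u^{1/i}(\tau)\in{\cal C}\ \text{ for all }\tau\le T\}.
$$
By Theorem~B and Fatou's lemma, $\int p_\e\,d\gamma\ge1-\e$. If $p_\e(u_0)>0$, then $u_0\in{\cal C}\subset\cR$. The tori which meet ${\cal C}$ form a compact subset of $Q$, so \eqref{closed} gives $\pi_T(u_0)\ge p_\e(u_0)$. Since $\e$ is arbitrary, $\pi_T=1$ almost everywhere with respect to $\gamma$. This holds for every integer $T$, so $\zeta=\infty$ a.s.\ for $\gamma$-almost every $u_0$.

Next we check that $\pi_T$ is lower semicontinuous on $\cR\cap H^2$. Let $u_i\to u_0$ in $H^2$ and $\pi_T(u_i)\le c$. Fix $l$. By \eqref{closed} there are $\nu_i\to0$ such that the solution with $\nu=\nu_i$, starting at $u_i$, stays in $\overline O_l$ up to time $T$ with probability at most $c+1/i$. Apply \eqref{A} to this sequence of solutions. We get that $q$, starting at $[u_0]$, stays in $O_l$ with probability at most $c$. Letting $l\to\infty$ we obtain $\pi_T(u_0)\le c$.

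Thus each set $\{\pi_T>1-1/j\}$ is open in $H^2$. By the first part of the proof, its intersection with $H^n$ is dense in $H^n$, for every $n\ge2$. Hence its intersection with $C^\infty$ is open and dense in $C^\infty$. The intersection of these sets over all integers $T$ and $j$ is the required residual set.

Finally, let $\zeta=\infty$ a.s. By \eqref{A}, the probability that $u^\nu$ stays in $\cR$ up to time $T$ tends to one, and $[u^\nu]\to q$ in distribution. Also by \eqref{A} and Lemma~\ref{apr}, $\liminf\PP\{\vartheta=T\}$ is arbitrarily close to one if $l$ and $\rho$ are large. So \eqref{equi} follows from Lemma~\ref{aver}.\qed

\section{Proof of Lemma \ref{cap}}\label{s7}

Put $m=M-\frac12\Delta\,{\rm Id}$. This matrix is traceless, and $\det m=1-\Delta^2/4$. Let $B$ be a closed ball of $H^n$ containing $\Omega_{\rho+1}$; it is compact in $H$. Throughout this section ``near'' refers to the topology of $H$, and all estimates are uniform in $\tau\in[0,T+1]$.

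We use the following remark. Let $y$ be a $C^1$-map from a neighbourhood of $u_1$ in $H$ to $\R^d$, with $dy(u_1)$ onto. Then
\begin{equation}\label{dens}
\text{the image under $y$ of $\gamma_\tau$, restricted near $u_1$, has a bounded density.}
\end{equation}
Indeed, $dy(u_1)$ is an isomorphism on some $d$-dimensional subspace of some $\Pi_NH$. The measure $\gamma_\tau$ is the product of a measure with bounded density on $\Pi_NH$ and a measure on the remaining modes. It remains to change variables on the planes parallel to that subspace. The same holds for maps of $(\lambda,u)\in\R\times H$ and the measure $d\lambda\times\gamma_\tau$.
\medskip

{\bf Step 1:} differentials of the monodromy matrix.

For a traceless complex matrix $c$ put
$$
Y(x)\,c\,Y(x)^{-1}=\begin{pmatrix}c_1&c_2\\c_3&-c_1\end{pmatrix}(x).
$$
By \eqref{zs},
\begin{equation}\label{c}
c_1'=uc_3+\bar uc_2,\qquad c_2'=-2i\lambda c_2-2uc_1,\qquad c_3'=2i\lambda c_3-2\bar uc_1 .
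\end{equation}
Variation of constants gives
$$
\ell_c(v):=\tr\big(c\,M^{-1}dM[v]\big)=\int_0^1(c_3v-c_2\bar v)\,dx,\qquad d\Delta=\ell_m .
$$
In particular, $\Re\ell_c\equiv0$ if and only if $c_3=\bar c_2$.

For a plane wave $u=Ae^{i\kappa x}$, $\kappa\in2\pi\Z$, a gauge transformation gives $M=\pm\exp U_0$, where $U_0$ is the matrix $U$ at $x=0$ with $\lambda$ replaced by $\lambda+\kappa/2$. So
$$
\Delta=\pm2\cos s,\qquad m=\pm\frac{\sin s}s\,U_0,\qquad s^2=(\lambda+\kappa/2)^2+|A|^2 .
$$
For non-real $\lambda$ we have $\p_\lambda s^2\ne0$. Consequently:
\smallskip

(P) {\it every non-real multiple eigenvalue of a plane wave is exactly double, and there $m=0$ and $\p_\lambda m$ is a non-zero multiple of $U_0$.}
\smallskip

We also claim:
\smallskip

(N) {\it if $0\ne u\in H^n$, $\lambda\notin\R$, $c\ne0$ and $\Re\ell_c\equiv0$, then $u$ is a plane wave and $c$ is a multiple of $U_0$.}
\smallskip

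Indeed, since $c_3=\bar c_2$, comparing the last two equations in \eqref{c} gives $c_2=i\theta u$ with the real function $\theta=\Im c_1/\Im\lambda$. The first equation then gives $c_1'=0$, so $\theta$ is constant. If $\theta=0$, then $c_2=c_3=0$ and $uc_1=0$, so $c=0$. Hence $\theta\ne0$, and the second equation reads $u'=(-2i\lambda+2ic_1/\theta)u$. Since $u$ is periodic, it is a plane wave. Then $c_1=\theta(\lambda+\kappa/2)$, that is, $c=i\theta U_0$.
\medskip

In Steps 2 and 3 we cover $\cZ$ by countably many sets $\cZ_i=\{u\in\cU_0:r(u)=0\}$. Each comes with a locally Lipschitz function $\psi:H\to[0,1]$, equal to $1$ on the open set $\cU_0$, and the function $r\ge0$ is locally Lipschitz near the support of $\psi$. Both $\psi$ and $r$ depend on $u$ only through $\Delta(\cdot,u)$. We shall prove that for small $\delta$ the set $B_\delta=B\cap{\rm supp}\,\psi\cap\{r\le\delta\}$ satisfies
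\begin{equation}\label{vol}
\gamma_\tau(B_\delta)\le C\delta,\qquad\int_{B_\delta}|\nabla r|^2\,d\gamma_\tau\le C\delta^2 .
\end{equation}
\medskip

{\bf Step 2:} real eigenvalues.

For real $\lambda$ we have $M\in SU(2)$ and $m\in su(2)$, and $|m|=(\det m)^{1/2}$ is a Euclidean norm on $su(2)$. For an integer $j$ take $\psi=1$, $\cU_0=H$ and
$$
r(u)=\min_{|\lambda|\le j}|m(\lambda,u)|=\min_{|\lambda|\le j}(1-\Delta^2/4)^{1/2}.
$$
The zero sets of these functions cover all potentials with a real periodic eigenvalue.

The map $(\lambda,u)\mapsto m\in su(2)$ is a submersion at each of its zeros. To see this, note that $M=\pm{\rm Id}$ there, and let $0\ne c\in su(2)$ annihilate all $u$-derivatives. Then $c_3=\bar c_2$, while $c_3=-\bar c_2$ holds in $su(2)$. So $c_2=c_3=0$, and by \eqref{c} $u=0$. But for $u=0$ the diagonal matrix $c$ does not annihilate $\p_\lambda M$.

By \eqref{dens} and compactness, the set $\{|\lambda|\le j+1,\ u\in B,\ |m|\le C\delta\}$ has measure $O(\delta^3)$. If $u\in B_\delta$, then $|m(\lambda,u)|\le C\delta$ on an interval of length $\delta$. Hence $\gamma_\tau(B_\delta)\le C\delta^2$. Since $|\nabla r|$ is bounded on $B$, we get \eqref{vol}.
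\medskip

{\bf Step 3:} non-real eigenvalues.

Let $\lambda_0\notin\R$ be a zero of exact multiplicity $N\ge2$ of the function $\Xi(\cdot,u_0)$, where $\Xi=\Delta-2$ or $\Xi=\Delta+2$. Take a small closed disc with centre $\lambda_0$, disjoint from $\R$. Let $\omega(u)$ be the maximum of $|\Delta(\cdot,u)-\Delta(\cdot,u_0)|$ over the concentric disc of double radius. If $\e_1$ is small and $\omega(u)<3\e_1$, then in the smaller disc $\p_\lambda^N\Xi(\cdot,u)\ne0$, and $\p_\lambda^{N-1}\Xi(\cdot,u)$ has exactly one zero $\lambda_*(u)$. This zero is analytic in $u$. Put
$$
\cF_j(u)=\p_\lambda^j\Xi(\lambda_*(u),u),\quad0\le j\le N-2,\qquad r=|(\cF_0,\dots,\cF_{N-2})| .
$$
Let $\cU_0=\{\omega<\e_1\}$, and let $\psi$ be a Lipschitz function of $\omega$, equal to $1$ for $\omega\le\e_1$ and to $0$ for $\omega\ge2\e_1$. If $(\lambda,u)$ is close to $(\lambda_0,u_0)$ and $\lambda$ is a zero of $\Xi(\cdot,u)$ of multiplicity $N$, then $\lambda=\lambda_*(u)$ and $r(u)=0$. By the Lindel\"of property, countably many sets $\{u\in\cU_0:r=0\}$ cover all potentials with a non-real multiple eigenvalue.

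By compactness it suffices to prove \eqref{vol} near a point $u_1\in B\cap{\rm supp}\,\psi$ with $r(u_1)=0$. Note that $u_1\ne0$, since the zero potential has only real eigenvalues. Let $d\ge0$ be the order of vanishing of $m(\cdot,u_1)$ at $\lambda_*$. As $\det m$ vanishes there to the exact order $N$, we have $2d\le N$. So either $d\le N-2$, or $N=2$ and $d=1$.

{\it Case $d\le N-2$.} At $u_1$ we have $\p_\lambda^{d+1}\Xi(\lambda_*)=0$, so the variation of $\lambda_*$ does not contribute to the differential of $\cF_d$. Since $d\Delta=\ell_m$, this differential equals $\ell_c$ with $c=\p_\lambda^dm(\lambda_*)\ne0$. If the real-linear map $\ell_c:H\to\C$ were not onto, then by (N) $u_1$ would be a plane wave. Then $N=2$ and $d=1$ by (P), which is excluded. So \eqref{dens} applies to $\cF_d$, and near $u_1$ the set $\{r\le\delta\}$ has measure $O(\delta^2)$. Since $|\nabla r|$ is bounded there, \eqref{vol} follows.

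{\it Case $N=2$, $d=1$.} Consider on traceless matrices the non-degenerate complex bilinear form $(c,c')=-\frac12\tr(cc')$, for which $(c,c)=\det c$. Evaluate $m$ and $\dot m=\p_\lambda m$ at $(\lambda_*(u),u)$. As $\p_\lambda\Delta=0$ there, we have $(m,\dot m)=0$. At $u_1$ we have $m=0$, and $(\dot m,\dot m)\ne0$ because $N=2$. So for $u$ near $u_1$ the complex plane $\dot m^\perp$ has a basis $f_1(u),f_2(u)$, smooth in $u$, with $(f_i,f_i)=0$ and $(f_1,f_2)=1$. Put $y_i=(m,f_i)$. Since $m\in\dot m^\perp$,
$$
1-\Delta(\lambda_*)^2/4=\det m=2y_1y_2 .
$$
Thus $\cF_0$ equals $y_1y_2$ times a smooth non-vanishing function. It follows that
$$
r\ge C^{-1}|y_1y_2|,\qquad|\nabla r|\le C(|y_1|+|y_2|).
$$
At $u_1$ we have $M=\pm{\rm Id}$ and $(\dot m,f_i)=0$, so $dy_i=\mp\frac12\ell_{f_i}$. If the real-linear map $(dy_1,dy_2):H\to\C^2$ were not onto, then $\Re\ell_c\equiv0$ for some non-zero $c\in\dot m^\perp$. By (N) and (P), $c$ would be proportional to $\dot m$. This is impossible, since $(\dot m,\dot m)\ne0$.

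So \eqref{dens} applies to $(y_1,y_2)$. The set $\{|y_1|,|y_2|\le1,\ |y_1y_2|\le C\delta\}\subset\C^2$ has volume $O(\delta^2|\log\delta|)$. Its section with a given $y_1$ has area at most $C\delta^2|y_1|^{-2}$. So the integral of $|y_1|^2$ over this set is $O(\delta^2)$, and the same is true for $|y_2|^2$. This proves \eqref{vol}.
\medskip

{\bf Step 4:} the barriers.

Let $\phi_\delta(s)$ equal $1$ for $s\le\delta^2$, $\ \log(s/\delta)/\log\delta$ for $\delta^2\le s\le\delta$, and $0$ for $s\ge\delta$. With $\chi$ as in the proof of Lemma~\ref{hit}, put
$$
g=\chi\,\psi\,\phi_\delta(r),\qquad\cU=\{u\in\cU_0:r<\delta^2\}.
$$
Since $\psi$ and $r$ are functions of $\Delta$, $g$ is a first integral. It is a $\rho$-barrier for $\cU\supset\cZ_i$. Divide the region $\delta^2\le r\le\delta$ into $O(|\log\delta|)$ dyadic layers. By \eqref{vol}, the integral of $|\nabla r|^2/r^2$ over each layer is bounded. Therefore
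$$
\cN(g)^2\le C\delta+C|\log\delta|^{-1},
$$
and this tends to zero with $\delta$.\qed

\section{Appendix}

\noindent{\it Proof of Lemma \ref{apr}.} By the H\"older and Gagliardo--Nirenberg inequalities, a monomial of degree $d$ in $R_n$, viewed as a multilinear form, is bounded by
$$
C\prod_i\|u_i\|_n^{\theta_i}\|u_i\|_0^{1-\theta_i},\qquad 0\le\theta_i\le1,\quad\sum_i\theta_i=\frac{2n+1-d/2}n<2 .
$$
So by Young's inequality $|R_n|+|LR_n|\le\frac12\|\p_x^nu\|_0^2+C(1+E_0)^{K_n}$, if $K_n$ is large. For large $C_n$ it follows that $1+\|u\|_n^2\le C\cE_n$ and $L\cE_n\le C\cE_n$.

The space $H^n$ is an algebra, and $\xi$ is continuous in every Sobolev space. So the contraction argument gives a unique local solution. It depends continuously on $u_0$, and it is smooth in $x$ if $u_0$ is smooth. For smooth solutions Ito's formula applies in $H^l$, and $d\vp[X]=0$ for a first integral $\vp$. This gives ii) up to the explosion time, first for smooth $u_0$ and then, by approximation, for all $u_0\in H^n$. Hence $e^{-C\tau}\cE_n(u(\tau))$ is a non-negative local supermartingale. This implies i) and global existence. In the original time $t$, \eqref{eq} differs from \eqref{nls} by a drift of order $\nu$ and a noise of order $\sqrt\nu$. So iii) follows from Duhamel's formula and Gronwall's lemma.\qed
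\medskip

\noindent{\it Proof of Lemma \ref{split}.} Let $A=i\p_x^2$, $X_3(u)=2i|u|^2u$, and let $\tau_h$ be the largest multiple of $h$ not exceeding $\tau$. Then
\begin{align*}
u_h(\tau)={}&e^{\tau_hA/\nu}u_0+\int_0^\tau e^{(\tau_h-s_h)A/\nu}\big(P(u_h(s))\,ds+d\xi(s)\big)\\
&+\sum_{0<jh\le\tau}\int_0^{h/\nu}e^{((\tau_h-jh+h)/\nu-t)A}X_3\big(S_tu_h(jh-0)\big)\,dt .
\end{align*}
Substitute the continuous process $u$ for $u_h$ in the right-hand side. The group $e^{tA}$ is unitary and strongly continuous in $H^n$. So, using Doob's inequality for the stochastic integral, we see that the result converges in probability, uniformly in $\tau\le T$, to Duhamel's formula for $u(\tau)$. The maps $P$ and $X_3\circ S_t$, $0\le t\le1$, are Lipschitz on bounded sets. Now apply Gronwall's lemma to $u_h-u$, up to the first time when its norm exceeds one.\qed
\medskip

\noindent{\it Proof of Lemma \ref{inv}.} We omit the index $\tau$. Let $w_N(t)$ solve $\dot w=\Pi_NX(w)$ with $w(0)=\Pi_Nu$, and put $S^N_tu=w_N(t)+(1-\Pi_N)u$. For $u\in H^n$, both $w_N(t)$ and $S_t^Nu$ converge to $S_tu$ in $H^n$, locally uniformly in $t$. The flow of $w_N$ is Hamiltonian, so it preserves the Lebesgue measure on $\Pi_NH$. By \eqref{V}, the measure $e^{-V\circ\Pi_N}\gamma$ is proportional to the product of $e^{-aE_{n+1}(w)/2}dw$ and the law of the remaining modes. So for a bounded continuous $F\ge0$ with bounded support,
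\begin{equation}\label{gal}
\int F(S_t^Nu)\,e^{-V(\Pi_Nu)-a\delta_N(u)/2}\,d\gamma=\int F\,e^{-V\circ\Pi_N}\,d\gamma,
\end{equation}
where $\delta_N(u)=E_{n+1}(w_N(t))-E_{n+1}(w_N(0))$.

For $w\in\Pi_NH$ we have $dE_{n+1}(w)[X(w)]=0$, and the differential of the quadratic part of $E_{n+1}$ vanishes on the modes $|k|>N$. Hence
$$
\delta_N(u)=-\int_0^tdR_{n+1}(w_N)\big[(1-\Pi_N)X_3(w_N)\big]\,ds .
$$
The points $w_N(s)$ lie in a compact subset of $H^n$, and $R_{n+1}$ is a continuous polynomial on $H^n$. So $\delta_N(u)\to0$ for each $u$. Apply Fatou's lemma on the left of \eqref{gal} and dominated convergence on the right. We get
$$
\int(F\circ S_t)\,e^{-V}d\gamma\le\int F\,e^{-V}d\gamma .
$$
Replacing $F$ by $F\circ S_t$ and $t$ by $-t$ gives the opposite inequality.\qed

\end{document}
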